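\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{problem}{Problem}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\Hol}{{\mathcal O}}
\newcommand{\Po}{{\mathcal P}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

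\begin{document}

\title{Convex domains with finite-volume quotients are symmetric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Kobayashi hyperbolic convex domain in $\C^n$ with a quotient of finite volume is biholomorphic to a bounded symmetric domain. No regularity of the boundary is assumed, and for a bounded domain it is enough to have convexity near one extreme boundary point. We also prove that an arbitrary bounded domain with a quotient of finite volume is the product of a bounded symmetric domain and a manifold with discrete automorphism group. These results remove the compactness hypothesis from theorems of Frankel and Nadel, and they apply to bounded domains covering quasi-projective manifolds. The proofs rest on a Liouville theorem for subharmonic functions with periods, and on a volume-preserving geodesic map for the Kobayashi metric of a nonsmooth convex domain.
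\end{abstract}

\maketitle

\section{Introduction}

A bounded domain with a small quotient is expected to be rigid. Margulis showed that the deck group has trivial center when the quotient is compact (cf. \cite{Lin}). Chen \cite[Theorem 1.9]{Chen} extended this to quasi-projective quotients, using a Liouville theorem which he derived from a Hardy-Sobolev type inequality. The extension matters because such coverings are abundant \cite{Griffiths}. For compact quotients there are also two structure theorems for the domain itself, due to Frankel \cite{Frankel89} and to Nadel and Frankel \cite{Nadel}, \cite{Frankel95}. In this paper we prove both for quotients of finite volume.

Let $\D$ be the unit disc and $\Hol(X,Y)$ the set of holomorphic maps from $X$ to $Y$. We call a connected complex manifold $X$ {\it C-hyperbolic\/} if its Carath\'eodory metric
$$
C_X(x,v)=\sup\{|dF_x(v)|:F\in \Hol(X,\D)\}
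$$
is positive for all $v\neq 0$. Bounded domains and their connected complex submanifolds are examples. Such an $X$ is Kobayashi hyperbolic, so $\Aut(X)$ is a real Lie group acting properly on $X$ (cf. \cite{Kobayashi}, \S 5.4). The {\it Carath\'eodory volume\/} $dV_X$ is the volume element for which the unit balls of $C_X$ have volume one.

\begin{definition}
A discrete subgroup $\Gamma\subset \Aut(X)$ has finite covolume if $X$ carries a $\Gamma$-invariant complete K\"ahler metric, with Ricci curvature bounded below, for which $X/\Gamma$ has finite volume.
\end{definition}

The group $\Gamma$ may have torsion and need not be finitely generated. The definition covers the two standard situations:
\begin{enumerate}
\item $X$ is a bounded pseudoconvex domain, and $X/\Gamma$ has finite volume for the complete K\"ahler-Einstein metric of Cheng-Yau and Mok-Yau \cite{ChengYau}, \cite{MokYau}.
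\item $\Gamma$ acts freely and $X/\Gamma$ is quasi-projective. Here one lifts a K\"ahler metric of Poincar\'e type, which is complete and has finite volume and bounded curvature (see e.g. \cite{Auvray}, \S 1).
\end{enumerate}

Our main result is the following.

\begin{theorem}\label{th:Convex}
Let $\Omega\subset \C^n$ be a convex domain which contains no complex affine line. If $\Aut(\Omega)$ has a discrete subgroup of finite covolume, then $\Omega$ is biholomorphic to a bounded symmetric domain.
\end{theorem}

On such a domain the Bergman, Carath\'eodory, Kobayashi and K\"ahler-Einstein metrics are uniformly equivalent (cf. \cite{Frankel91}, \cite{Yeung}). Thus the volume may be measured with any one of them.

\begin{corollary}\label{cor:Zariski}
A bounded convex domain which covers a quasi-projective manifold is biholomorphic to a bounded symmetric domain.
\end{corollary}

For compact quotients, Theorem \ref{th:Convex} is the theorem of Frankel \cite{Frankel89}, which settled a conjecture stated by Yau \cite{Yau}. The finite-volume case has been a well-known question (see \cite{LiuWu}). The earlier results known to us need a smooth boundary. Zimmer \cite{Zimmer} treated convex domains with $C^{1,\varepsilon}$ boundary, and Liu-Wu \cite{LiuWu} treated convex domains with $C^1$ boundary under an irreducibility assumption on the group. In both cases the domain is the ball.

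Convexity is in fact needed only near one point.

\begin{theorem}\label{th:Local}
Let $\Omega\subset \C^n$ be a bounded domain such that $\Aut(\Omega)$ has a discrete subgroup of finite covolume. Suppose that, in some holomorphic coordinates on a neighborhood $U$ of a point $p\in \partial\Omega$, the set $\Omega\cap U$ is convex and $p$ is an extreme point of its closure. Then $\Omega$ is biholomorphic to a bounded symmetric domain.
\end{theorem}

\begin{remark}
The assumption that $p$ is extreme cannot be dropped, since any product $\D\times Y$ is convex near the points of $\partial \D\times Y$.
\end{remark}

The Teichm\"uller space of a closed surface of genus at least two covers a quasi-projective manifold, and it is not symmetric \cite{Royden}. Hence Corollary \ref{cor:Zariski} contains Siu's conjecture \cite{Siu} that this space is not a bounded convex domain, which Markovic \cite{Markovic} proved by methods special to Teichm\"uller theory. Likewise, Theorem \ref{th:Local} extends the theorem of Gupta-Seshadri \cite{GuptaSeshadri} that no bounded realization of this space is strictly convex near a boundary point.

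Without any convexity, we have a splitting theorem.

\begin{theorem}\label{th:Splitting}
Let $X$ be a C-hyperbolic manifold, for instance a bounded domain in $\C^n$, and let $\Gamma\subset \Aut(X)$ be a discrete subgroup of finite covolume. Then
$$
X\cong \Sigma\times Y,\ \ \ \Aut(X)=\Aut(\Sigma)\times \Aut(Y),
$$
where $\Sigma$ is a bounded symmetric domain and $\Aut(Y)$ is discrete. Either factor may be a point. Moreover, if $\Gamma_\Sigma=\Gamma\cap \Aut(\Sigma)$ and $\Gamma_Y=\Gamma\cap \Aut(Y)$, then $\Gamma_\Sigma\times \Gamma_Y$ has finite index in $\Gamma$, and $\Sigma/\Gamma_\Sigma$ and $Y/\Gamma_Y$ have finite Carath\'eodory volume.
\end{theorem}

In particular, a bounded domain which is a Galois covering of a quasi-projective manifold, and is not a product, is symmetric or has discrete automorphism group.

For the universal covering of a compact manifold with ample canonical bundle, Nadel \cite{Nadel} proved that the identity component of the automorphism group is semisimple. Frankel \cite{Frankel95} then obtained the splitting by means of harmonic maps. For bounded pseudoconvex domains with a manifold quotient of finite K\"ahler-Einstein volume, semisimplicity is due to Liu-Wu \cite{LiuWu}. They also proved symmetry when the automorphism group is not discrete, the domain is contractible and uniformly squeezing, and $\Gamma$ is irreducible. Theorem \ref{th:Splitting} needs no assumption on the topology of $X$, on its squeezing function or on the structure of $\Gamma$.

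Our proof of Theorem \ref{th:Splitting} does not use harmonic maps. Following Chen \cite{Chen}, we build a plurisubharmonic (psh) function from the Carath\'eodory metric and apply a Liouville theorem to it. This shows that every invariant tensor made from complete vector fields vanishes on $X$. For the Casimir tensors, the vanishing forces the orbits of the automorphism group to be complex submanifolds, and the splitting follows.

For Theorem \ref{th:Convex} it remains to exclude a convex domain with discrete automorphism group. Frankel's affine rescaling \cite{Frankel89} shows that in such a domain the Kobayashi indicatrices along an orbit shrink at less than the maximal rate. On the other hand, they shrink at the maximal rate, on average, along every complex geodesic. The two facts are incompatible if geodesics return to a compact part of the quotient with a fixed probability. The Kobayashi metric is too rough to define a geodesic flow in the classical way, and we construct a volume-preserving substitute from the normal bundle of a convex set. Rescaling was used to produce one-parameter groups also by Kim \cite{Kim}, and it was combined with the recurrence of Teichm\"uller geodesics in \cite{GuptaSeshadri}.

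Section 2 contains the Liouville theorem and Section 3 the vanishing theorem. Theorem \ref{th:Splitting} is proved in Section 4. Sections 5 and 6 treat rescaling and extremal discs in convex domains. Theorems \ref{th:Convex} and \ref{th:Local} are proved in Section 7.

\section{A Liouville theorem for subharmonic functions with periods}

Let $\Gamma$ act properly discontinuously on a manifold $X$. Fix a smooth function $\beta\ge 0$ with $\sum_{\gamma}\beta\circ\gamma=1$, whose support meets $\Gamma E$ in a compact set whenever $E$ is compact. For an invariant measure $\nu$ and an invariant function $f\ge 0$, we set
$$
\int_{X/\Gamma}f\,d\nu=\int_X \beta f\,d\nu.
$$
If $\beta'\ge 0$ is measurable and $\sum_\gamma \beta'\circ\gamma=1$ a.e., then
\begin{equation}\label{eq:Cutoff}
\int_X \beta f\,d\nu=\sum_\gamma\int_X \beta\,(\beta'\circ\gamma)f\,d\nu=\sum_\gamma\int_X(\beta\circ\gamma^{-1})\,\beta' f\,d\nu=\int_X\beta' f\,d\nu.
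\end{equation}
Since $\sum_\gamma d(\beta\circ\gamma)=0$, Green's formula holds on $X/\Gamma$ for invariant data whose support is compact modulo $\Gamma$.

The next result is a variant of \cite[Theorem 1.8]{Chen} in which the function may have periods. Its proof adapts the integral inequality of \cite[Proposition 1.4]{Chen}.

\begin{proposition}\label{prop:Liouville}
Let $X$ be a connected complete Riemannian manifold, $\rho$ the distance from a point $x_0$, and $\Gamma$ a discrete group of isometries such that $X/\Gamma$ has finite volume. Let $u:X\to[-\infty,\infty)$ be subharmonic, with $e^u$ locally Lipschitz. Suppose that
$$
u\le A(1+\rho)\ \ \ \text{and}\ \ \ u\circ\gamma=u+\chi(\gamma),\ \ \gamma\in\Gamma,
$$
for some $A>0$ and some homomorphism $\chi:\Gamma\to\R$. Then $u$ is harmonic on the open set $X_+=\{u>-\infty\}$.
\end{proposition}

\begin{proof}
We may assume $X_+\neq\emptyset$. Set
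$$
v(x)=\inf_{\gamma\in\Gamma}\left[\chi(\gamma)+A(1+d(x,\gamma x_0))\right].
$$
Since $u(x)=\chi(\gamma)+u(\gamma^{-1}x)$, we have $v\ge u$. Thus $v$ is finite at some point, hence it is finite everywhere and $A$-Lipschitz. Also $v\circ\gamma=v+\chi(\gamma)$, so $w:=u-v\le 0$ is invariant.

On $X_+$, the vector field $\nabla u$ and the positive measure $\nu=\Delta u$ are invariant. For $R,\varepsilon,\delta>0$ put
$$
\phi=\min\left\{1,\left(2-d(\cdot,\Gamma x_0)/R\right)_+\right\},\ \ \ \theta=\phi^2(e^{\varepsilon w}-\delta)_+.
$$
The function $\theta$ is invariant and locally Lipschitz. Its support lies in $X_+$ and is compact modulo $\Gamma$. Almost everywhere on $\{e^{\varepsilon w}>\delta\}$ we have
$$
-\nabla\theta\cdot\nabla u\le e^{\varepsilon w}\left[-\varepsilon\phi^2|\nabla u|^2+\phi|\nabla u|\,(\varepsilon A\phi+2|\nabla\phi|)\right]
\le \frac{(\varepsilon A+2/R)^2}{4\varepsilon}.
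$$
By Green's formula,
$$
\int_{X/\Gamma}\theta\,d\nu\le \frac{(\varepsilon A+2/R)^2}{4\varepsilon}\,{\rm vol}(X/\Gamma).
$$
Letting $\delta\to0$ and $R\to\infty$, we get
$$
\int_{X_+/\Gamma}e^{\varepsilon w}d\nu\le \frac{\varepsilon A^2}{4}\,{\rm vol}(X/\Gamma).
$$
As $\varepsilon\downarrow 0$, the integrand increases to $1$. Hence $\nu=0$ on $X_+$.
\end{proof}

\section{Complete vector fields and invariant tensors}

In this section and the next, $X$ and $\Gamma$ are as in Theorem \ref{th:Splitting}. We fix a K\"ahler metric as in the definition of finite covolume, and write $\rho=d(x_0,\cdot)$. Psh functions are subharmonic for this metric.

Let $G$ be the identity component of $\Aut(X)$. We identify its Lie algebra $\fg$ with the real Lie algebra of holomorphic vector fields whose flow exists for all real times. The group $\Gamma$ acts on $\fg$ by push-forward, and this action preserves brackets.

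\begin{lemma}\label{lm:Growth}
For every $Z\in\fg$ there is a constant $C$ such that $|ZF|\le Ce^{C\rho}$ for all $F\in\Hol(X,\D)$.
\end{lemma}

\begin{proof}
We argue as in Bernstein's theorem on separate analyticity. Let $\Phi_t$ be the flow of $Z$. For $\sigma\in\R$ define
$$
F_\sigma(x)=\frac1{\sqrt\pi}\int_\R F(\Phi_t x)\,e^{-t^2-i\sigma t}dt.
$$
Then $F_\sigma$ is holomorphic on $X$ and $|F_\sigma|\le 1$.

Choose $\delta>0$ so that the flow starting in $\{\rho\le 1\}$ exists for complex times of modulus less than $2\delta$. If $\rho(x)\le1$, then $t+is\mapsto\Phi_t(\Phi_{is}x)$ is holomorphic in the strip $|s|<2\delta$. Moving the line of integration to $s=\pm\delta$, we obtain
$$
|F_\sigma|\le e^{\delta^2-\delta|\sigma|}\ \ \ \text{on }\{\rho\le1\}.
$$
By the Laplacian comparison theorem (cf. \cite{SchoenYau}, Chapter I), there is $b>0$ with $\Delta\rho\le b$ on $\{\rho>1\}$ in the sense of distributions. Thus $e^{-b\rho}$ is subharmonic there. The function
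$$
\log|F_\sigma|-\delta^2+\delta|\sigma|\left(e^{-b\rho}-e^{-bR}\right)
$$
is nonpositive on $\{\rho\le 1\}$ and on $\{\rho=R\}$, hence on $\{\rho\le R\}$ by the maximum principle. Letting $R\to\infty$, we get
$$
|F_\sigma|\le e^{\delta^2}\exp\left(-\delta|\sigma|e^{-b\rho}\right)\ \ \ \text{on }X.
$$
Now $ZF(x)$ is the derivative of $F(\Phi_tx)e^{-t^2}$ at $t=0$. By Fourier inversion,
$$
|ZF|\le \int_\R|\sigma|\,|F_\sigma|\,d\sigma\le 2e^{\delta^2}\delta^{-2}e^{2b\rho}. \qedhere
$$
\end{proof}

Let $\fg_\C=\fg\otimes_\R\C$, and let $e_x:\fg_\C\to T_xX$ be the complex linear map given by evaluation at $x$. Each $s\in\fg_\C^{\otimes k}$ defines a holomorphic tensor field $s(x)=e_x^{\otimes k}(s)$ on $X$.

\begin{proposition}\label{prop:Vanishing}
Let $k\ge1$ and $s\in\fg_\C^{\otimes k}$. If $\C s$ is invariant under $\Gamma$, then $s(x)=0$ for all $x\in X$.
\end{proposition}

\begin{proof}
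Suppose not. Set
$$
N(x)=\sup\left|\langle dF_1\otimes\cdots\otimes dF_k,s(x)\rangle\right|,
$$
where $F_1,\dots,F_k$ range over $\Hol(X,\D)$. The holomorphic functions inside the modulus are locally uniformly bounded. Hence $N$ is locally Lipschitz and $u=\log N$ is psh. As $X$ is C-hyperbolic, $N(x_1)>0$ at some point $x_1$.

If $\gamma_*s=c(\gamma)s$, then $u\circ\gamma=u-\log|c(\gamma)|$. By Lemma \ref{lm:Growth}, $u\le A(1+\rho)$ for some $A$. Proposition \ref{prop:Liouville} shows that $u$ is harmonic near $x_1$.

By Montel's theorem, the supremum at $x_1$ is attained by some $F_1,\dots,F_k$, and their differentials at $x_1$ are nonzero. Put
$$
u_1=\log\left|\langle dF_1\otimes\cdots\otimes dF_k,s\rangle\right|-\sum_{j=1}^k\log(1-|F_j|^2).
$$
Composing each $F_j$ with an automorphism of $\D$ which sends $F_j(x)$ to $0$, we see that $u_1(x)\le u(x)$ for every $x$. Also $u_1(x_1)\ge u(x_1)$. Thus $u_1-u$ is smooth near $x_1$ and has a maximum there. But $\Delta(u_1-u)(x_1)=\Delta u_1(x_1)>0$, a contradiction.
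\end{proof}

\section{Proof of Theorem \ref{th:Splitting}}

If $\fg=0$, we take $Y=X$, and only the volume estimate in Step 5 is needed. So assume $\fg\ne0$. For the standard facts on semisimple Lie algebras and groups used below, see \cite{Bourbaki} and \cite{Helgason}.

\medskip

{\it Step 1. The algebra $\fg$ is semisimple.} The use of an abelian ideal here goes back to Nadel \cite{Nadel}. Suppose that the radical of $\fg$ is nonzero, and let $\fa$ be the last nonzero term of its derived series. Then $\fa$ is abelian and is preserved by every automorphism of $\fg$. If $Z_1,\dots,Z_k$ is a basis of $\fa$, the line spanned by $Z_1\wedge\cdots\wedge Z_k$ is $\Gamma$-invariant. By Proposition \ref{prop:Vanishing}, the vectors $Z_j(x)$ are linearly dependent over $\C$ at every point $x$.

The closure of $\exp\fa$ in $G$ is a connected abelian Lie group, so it has only countably many compact subgroups. Its stabilizers are compact, and the fixed set of a nontrivial automorphism is nowhere dense. By Baire's theorem, some point $x$ has trivial stabilizer in this group. No nonzero element of $\fa$ vanishes at $x$.

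The linear dependence at $x$ gives $Z,Z'\in\fa$, not both zero, with $Z'(x)=iZ(x)$. Since the flows of $Z$ and $Z'$ commute and are holomorphic, this relation holds along the whole orbit of $x$. Hence
$$
s+it\mapsto \exp(sZ+tZ')\,x
$$
is a holomorphic map from $\C$ to $X$. It is constant because $X$ is C-hyperbolic. Thus $Z(x)=Z'(x)=0$, a contradiction.

\medskip

{\it Step 2. For every $x$, the subalgebra $\fh_x=\ker e_x$ contains a Borel subalgebra of $\fg_\C$.} Let $B$ be the Killing form, and let $\fn$ be the orthogonal complement of $\fh_x$ with respect to $B$. For each $k\ge1$ there is a unique symmetric tensor $s_k\in\fg_\C^{\otimes k}$ with
$$
\langle B(W,\cdot)^{\otimes k},s_k\rangle={\rm tr}\,({\rm ad}\,W)^k,\ \ \ W\in\fg_\C.
$$
It is fixed by every automorphism of $\fg_\C$, so $s_k(x)=0$ by Proposition \ref{prop:Vanishing}. If $W\in\fn$, then $B(W,\cdot)=\xi\circ e_x$ for some covector $\xi$ at $x$. Therefore
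$$
{\rm tr}\,({\rm ad}\,W)^k=\langle\xi^{\otimes k},s_k(x)\rangle=0,\ \ \ k\ge1.
$$
So $\fn$ consists of nilpotent elements, and the case $k=2$ gives
\begin{equation}\label{eq:Coisotropic}
\fn\subset\fn^\perp=\fh_x.
\end{equation}
The invariance of $B$ gives $[\fh_x,\fn]\subset\fn$, so $\fn$ is a subalgebra. It is nilpotent by Engel's theorem, and thus lies in a Borel subalgebra $\fb$. The nilpotent elements of $\fb$ form the space $[\fb,\fb]=\fb^\perp$. Hence $\fn\subset\fb^\perp$, that is, $\fb\subset\fh_x$.

\medskip

{\it Step 3. Every orbit of $G$ is a complex submanifold, and every stabilizer is the subgroup associated with a Cartan decomposition.} The stabilizer $G_x$ is compact. Its Lie algebra $\fg_x$ has complexification $\fh_x\cap\overline{\fh_x}$, where the bar is conjugation with respect to $\fg$. Two Borel subalgebras always contain a common Cartan subalgebra. So by Step 2, $\fg_x$ has the same rank as $\fg$.

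Let $\ft$ be a maximal abelian subalgebra of $\fg_x$. Then $\ft_\C$ is a Cartan subalgebra of $\fg_\C$, and its root spaces satisfy $\overline{\fg^\alpha}=\fg^{-\alpha}$. The algebra $\fh_x$ is the sum of $\ft_\C$ and some root spaces. It contains at least one of $\fg^\alpha$ and $\fg^{-\alpha}$ for each $\alpha$, since otherwise both lie in $\fn$, contrary to (\ref{eq:Coisotropic}).

Set $\fm_\alpha=\fg\cap(\fg^\alpha+\fg^{-\alpha})$. If, say, $\fg^{-\alpha}\subset\fh_x$, then $e_x(W+\overline W)=e_x(W)$ for $W\in\fg^\alpha$. Hence $e_x(\fm_\alpha)$ is a complex subspace of $T_xX$, and so is $e_x(\fg)=T_x(Gx)$. The orbits are closed by properness, and they are therefore complex submanifolds.

As $G_x$ is compact, there is a Cartan decomposition $\fg=\fk\oplus\fp$ with $\fg_x\subset\fk$. The algebra $\fk$ is the sum of $\ft$ and some of the $\fm_\alpha$. For such an $\alpha$, the algebra $\fm_\alpha+[\fm_\alpha,\fm_\alpha]$ is isomorphic to ${\mathfrak{su}}(2)$, and $[\fm_\alpha,\fm_\alpha]\subset\ft$. The orbit of $x$ under the corresponding compact group has tangent space $e_x(\fm_\alpha)$ at $x$. It is thus a compact connected complex submanifold of $X$, hence a point. This proves $\fg_x=\fk$.

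The connected subgroup of $G$ with Lie algebra $\fk$ is its own normalizer. It is the identity component of $G_x$, so it equals $G_x$. Since all Cartan decompositions are conjugate, so are all stabilizers. Each stabilizer contains the center and the compact factors of $G$. These act trivially on $X$, so they are trivial.

\medskip

{\it Step 4. The splitting.} Put $K=G_{x_0}$ and $\Sigma=Gx_0\cong G/K$. This is a symmetric space of noncompact type with an invariant complex structure, hence a bounded symmetric domain (cf. \cite{Helgason}, Chapter VIII). Let $Y$ be the fixed set of $K$, which is a closed complex submanifold of $X$. By Step 3, each orbit meets $Y$ in exactly one point, and the stabilizer of that point is $K$. Thus
$$
\Theta:\Sigma\times Y\to X,\ \ \ \Theta(gx_0,y)=gy,
$$
is a smooth $G$-equivariant bijection.

Take a slice for the proper action of $G$ at a point $y\in Y$ \cite{Palais}. The stabilizer of any point of the slice is contained in $K$ and conjugate to $K$, so it equals $K$. Hence the slice lies in $Y$, and $T_yX=T_y(Gy)+T_yY$. The sum is direct because $K$ fixes no nonzero vector of $\fg/\fk$. So $\Theta$ is a diffeomorphism, and in particular $Y$ is connected.

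For $y\in Y$ the map $e_y$ has rank $\dim_\C\Sigma$, so $\fh_y$ depends continuously on $y$. Each $\fh_y$ is a sum of root spaces and one fixed $\ft_\C$, which leaves finitely many possibilities. Hence $\fh_y=\fh_{x_0}$ for all $y\in Y$. At $(x_0,y)$, the differential of $\Theta$ is the inclusion on $T_yY$, and on $T_{x_0}\Sigma$ it sends $e_{x_0}(Z)$ to $e_y(Z)$. The latter map is complex linear because $\ker e_{x_0}=\ker e_y$. By equivariance, $\Theta$ is biholomorphic.

The identity component of $\Aut(Y)$ acts on $X$ as a subgroup of $G$, while $G$ acts trivially on the factor $Y$. So $\Aut(Y)$ is discrete. An automorphism of $X$ normalizes $G$. It therefore permutes the orbits $\Sigma\times\{y\}$, and also the fixed sets $\{z\}\times Y$ of the stabilizers. This gives $\Aut(X)=\Aut(\Sigma)\times\Aut(Y)$.

\medskip

{\it Step 5. The quotient.} By the Cheng-Yau gradient estimate (cf. \cite{SchoenYau}, Chapter I), the functions in $\Hol(X,\D)$ have uniformly bounded gradients. Hence $dV_X$ is at most a constant times the Riemannian volume. Since $C_X\ge\max\{C_\Sigma,C_Y\}$, we also have $dV_\Sigma\times dV_Y\le dV_X$. Thus $X/\Gamma$ has finite volume for $dV_\Sigma\times dV_Y$.

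Choose a nonempty open set $U\subset Y$ which is disjoint from its translates by nontrivial elements of $\Aut(Y)$. Then $(\Sigma/\Gamma_\Sigma)\times U$ injects into $X/\Gamma$. So $\Gamma_\Sigma$ is a lattice in $\Aut(\Sigma)$. By the Borel density theorem (cf. \cite{Raghunathan}, Chapter V), its normalizer in $\Aut(\Sigma)$ is discrete, and therefore contains $\Gamma_\Sigma$ with finite index. The projection $\Gamma\to\Aut(\Sigma)$ takes values in this normalizer, and the preimage of $\Gamma_\Sigma$ is $\Gamma_\Sigma\times\Gamma_Y$. Hence this subgroup has finite index in $\Gamma$. It follows that $Y/\Gamma_Y$ has finite volume as well. \qed

\section{Rescaling of convex domains}

In this section and the next, $\Omega\subset\C^n$, $n\ge1$, is a convex domain containing no complex affine line. In suitable affine coordinates it lies in a product of half-planes \cite{Barth}. So it is biholomorphic to a bounded domain. Moreover, a sequence $\psi_j\in\Hol(\D,\Omega)$ has a subsequence converging in $\Hol(\D,\Omega)$ whenever $\psi_j(0)$ converges in $\Omega$.

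We write $\xi\cdot v=\sum\xi_jv_j$, and we identify $T^*\Omega$ with $\Omega\times\C^n$. The Kobayashi indicatrix and the dual Kobayashi metric are
$$
I_x=\{\psi'(0):\psi\in\Hol(\D,\Omega),\ \psi(0)=x\},\ \ \ H(x,\xi)=\max_{v\in I_x}\Re\,\xi\cdot v.
$$
For $0<r<1$, set
$$
W_r=\{(\psi(0),\psi(r)):\psi\in\Hol(\D,\Omega)\},\ \ \ Q_r=\frac{1+r}{1-r}.
$$
The set $\Hol(\D,\Omega)$ is convex. It follows that $H(x,\xi)$ is a complex norm in $\xi$ and a concave function of $x$, and that $W_r$ is convex. The set $W_r$ is closed in $\Omega\times\Omega$. It is invariant under $\Aut(\Omega)$ and under interchange of the two factors.

Let $\B$ be the unit ball of $\C^n$. By John's theorem, for each $y\in\Omega$ we can fix a complex affine automorphism $A_y$ of $\C^n$ with
\begin{equation}\label{eq:John}
A_y(y)=0,\ \ \ \B\subset dA_y(I_y)\subset \sqrt{2n}\,\overline{\B}.
\end{equation}
For $\psi\in\Hol(\D,\Omega)$ and $0<t<1$, the point
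$$
\psi(0)+\frac t2\psi'(0)=\frac1{2\pi}\int_0^{2\pi}\psi(te^{i\theta})(1+\cos\theta)\,d\theta
$$
lies in $\Omega$. Therefore
\begin{equation}\label{eq:Ball}
\tfrac12\B\subset A_y\Omega.
\end{equation}

\begin{lemma}\label{lm:Harnack}
If $(x,y)\in W_r$, then for all $\xi\in\C^n$,
$$
H(x,\xi)\le \min\left\{Q_r,\ 1+2|A_y(x)|\right\}H(y,\xi).
$$
In particular, $I_x\subset Q_rI_y$.
\end{lemma}

\begin{proof}
Let $\xi\neq0$. By concavity, there is a real affine function $a$ with $a\ge H(\cdot,\xi)>0$ on $\Omega$ and $a(y)=H(y,\xi)$. Harnack's inequality on a disc through $x$ and $y$ gives $a(x)\le Q_r\,a(y)$. Since $a\circ A_y^{-1}$ is positive on $\frac12\B$, its gradient has length at most $2a(y)$. This gives the other bound.
\end{proof}

The next lemma is a form of Frankel's rescaling theorem \cite{Frankel89}. We include a proof. Convergence of convex domains means local Hausdorff convergence of their closures.

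\begin{lemma}\label{lm:Rescaling}
Let $X\subset\C^n$ be a bounded domain. Let $g_j:\Omega\to X$ be injective holomorphic maps such that each compact subset of $X$ lies in $g_j(\Omega)$ for all large $j$. Suppose $y_j\in\Omega$ and $x_j=g_j(y_j)$ converges in $X$. Then a subsequence of the domains $A_{y_j}\Omega$ converges to a convex domain $\Omega_\infty$ which is biholomorphic to $X$.
\end{lemma}

\begin{proof}
By (\ref{eq:Ball}) and Blaschke's selection theorem, we may assume that $A_{y_j}\Omega$ converges to a convex domain $\Omega_\infty\ni0$. Each compact subset of $\Omega_\infty$ lies in $A_{y_j}\Omega$ for large $j$. Set $f_j=A_{y_j}\circ g_j^{-1}$, so that $f_j(x_j)=0$.

Let $E\subset X$ be compact. There are a compact set $E'\subset X$, an integer $N$ and $\delta>0$ with the following property. For $z\in E$, the ball $z+\delta\B$ lies in $E'$, and $z$ is joined to each $x_j$ by a chain of $N$ affine discs in $E'$, consecutive points being the images of $0$ and $1/2$. For large $j$ the map $g_j^{-1}$ is defined on $E'$. Lemma \ref{lm:Harnack} then gives
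$$
(dg_j^{-1})_z(\delta\B)\subset I_{g_j^{-1}(z)}\subset 3^NI_{y_j}.
$$
By (\ref{eq:John}), the differentials $df_j$ are uniformly bounded on $E$.

After passing to a subsequence, $f_j\to f:X\to\overline{\Omega_\infty}$ and $f_j^{-1}\to g:\Omega_\infty\to\overline X$, locally uniformly. The map $f$ takes the value $0$. The maximum principle, applied to supporting half-spaces, gives $f(X)\subset\Omega_\infty$. Hence $g\circ f={\rm id}$. The Jacobian of $g$ is thus not identically zero, and by Hurwitz's theorem it has no zeros. Consequently each value of $g$ is also a value of $f_j^{-1}$ for large $j$. So $g(\Omega_\infty)\subset X$, and $f\circ g={\rm id}$.
\end{proof}

When the automorphism group is discrete, the exponent in Lemma \ref{lm:Harnack} improves along orbits.

\begin{proposition}\label{prop:Gap}
Suppose that $\Aut(\Omega)$ is discrete, and let $E\subset\Omega$ be compact. There are constants $0<\alpha<1$ and $C\ge 1$ such that
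$$
H(x,\xi)\le C\,Q_r^\alpha\,H(y,\xi)
$$
for all $0<r<1$, all $\xi\in \C^n$ and all $(x,y)\in W_r$ with $y\in\Aut(\Omega)E$.
\end{proposition}

\begin{proof}
We first show that there is $c\in(0,1]$ such that, for every $y\in\Aut(\Omega)E$, some complex affine function $\ell$ satisfies
\begin{equation}\label{eq:Cone}
\ell(0)=1,\ \ \ \Re\ell(z)\ge c\,(1+|z|)\ \ \text{on }A_y\Omega.
\end{equation}
Otherwise there are $\gamma_j\in \Aut(\Omega)$ and $y_j\in\gamma_jE$ for which (\ref{eq:Cone}) cannot be achieved with $c=1/j$. Let $\iota$ map $\Omega$ biholomorphically onto a bounded domain, and apply Lemma \ref{lm:Rescaling} to a subsequence of $g_j=\iota\circ\gamma_j^{-1}$. We find that $A_{y_j}\Omega\to\Omega_\infty\cong\Omega$ along a subsequence.

If $\overline{\Omega_\infty}$ contained a real line, the translations along it would preserve $\Omega_\infty$, and $\Aut(\Omega)$ would not be discrete. So the recession cone of $\overline{\Omega_\infty}$ contains no line. Hence some real linear function $m$ satisfies $m(z)\ge2|z|$ on this cone. For a sufficiently large $R$, we then have $m(z)>|z|$ on $\overline{\Omega_\infty}\cap\{|z|=R\}$. The same holds on $A_{y_j}\Omega\cap\{|z|=R\}$ for large $j$. Since $A_{y_j}\Omega$ is convex and contains $0$, it holds on $A_{y_j}\Omega\cap\{|z|\ge R\}$. Thus $m(z)+C'\ge1+|z|$ on $A_{y_j}\Omega$, with $C'$ independent of $j$. Taking $\Re\ell=1+m/C'$ contradicts the choice of $y_j$.

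Now let $(x,y)$ be as in the statement and $\ell$ as in (\ref{eq:Cone}). By (\ref{eq:Ball}), $|\ell(z)|\le1+2|z|$, so $\Re\ell\ge\frac c2|\ell|$ on $A_y\Omega$. Define $\alpha\in(0,1)$ by $\cos(\alpha\pi/2)=c/2$. Then $(\ell\circ A_y)^{1/\alpha}$ is holomorphic on $\Omega$, has nonnegative real part, and equals $1$ at $y$. By the Schwarz lemma on a disc through $y$ and $x$, its modulus at $x$ is at most $Q_r$. Hence
$$
c\,(1+|A_y(x)|)\le|\ell(A_y(x))|\le Q_r^\alpha.
$$
Lemma \ref{lm:Harnack} gives the conclusion with $C=2/c$.
\end{proof}

\section{Extremal discs and an invariant measure}

For a holomorphic function $q$ on $\D$, define the harmonic function
$$
\Po q(\zeta)=\Re\left[\frac{q(\zeta)-q(0)}{\zeta}+\overline{q(0)}\,\zeta\right].
$$
If $q$ belongs to the Hardy space $H^1(\D)$, then $\Po q$ is the Poisson integral of the boundary function $\Re(\bar\zeta q)$. For every $q$ and $0<r<1$,
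\begin{equation}\label{eq:Values}
\Po q(0)=\Re q'(0),\ \ \ \Po q(r)=\frac{1-r^2}{r}\,\Re\left[\frac{q(r)}{1-r^2}-q(0)\right].
\end{equation}
We call $(\varphi,h)\in\Hol(\D,\Omega)\times\Hol(\D,\C^n)$ an {\it extremal pair\/} if
\begin{equation}\label{eq:Extremal}
\Po\left(h\cdot(\psi-\varphi)\right)\le0\ \ \text{on }\D\ \ \text{for all }\psi\in\Hol(\D,\Omega).
\end{equation}
This is a version of a complex geodesic together with its dual map, in the sense of Lempert \cite{Lempert81}. The next lemma is the duality argument of Royden-Wong \cite{RoydenWong}, written so as to allow unbounded domains.

\begin{lemma}\label{lm:Duality}
Let $0\le a<1$ and let $h_0:\C\to\C^n$ be a polynomial map. Suppose that $\varphi$ maximizes $\Lambda(\psi)=\Po(h_0\cdot\psi)(a)$ over $\Hol(\D,\Omega)$. Then there is a holomorphic map $h=h_0+\zeta(\zeta-a)k$, with $k\in\Hol(\D,\C^n)$, such that $(\varphi,h)$ is an extremal pair.
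\end{lemma}

\begin{proof}
After a translation, $0\in\Omega$. Let $p$ be the Minkowski functional of $\Omega$, and put $M=\Lambda(\varphi)\ge0$. Let ${\mathcal A}\subset C(\partial\D,\C^n)$ be the space of maps with components in the disc algebra. If $\psi\in{\mathcal A}$ and $t>\max_{\partial\D}p(\psi)$, then $\psi/t\in\Hol(\D,\Omega)$. Thus $\Lambda(\psi)\le M\max_{\partial\D}p(\psi)$ on ${\mathcal A}$. By the Hahn-Banach theorem, there is a $\C^n$-valued measure $\mu$ on $\partial\D$ such that $\Lambda(\psi)=\Re\int\psi\cdot d\mu$ on ${\mathcal A}$, and
\begin{equation}\label{eq:HB}
\Re\int f\cdot d\mu\le M\ \ \ \text{for all continuous }f:\partial\D\to\Omega.
\end{equation}
The harmonic measure at $a$ is
$$
d\omega_a=\frac{(1-a^2)\,\zeta}{(\zeta-a)(1-a\zeta)}\,\frac{d\theta}{2\pi},\ \ \ \zeta=e^{i\theta}.
$$
The measure $\mu-\bar\zeta h_0\,\omega_a$ annihilates the complex space ${\mathcal A}$. By the theorem of F. and M. Riesz, it equals $\zeta k_1\,d\theta$ with $k_1\in H^1(\D)^n$. Hence $\mu=\bar\zeta h\,\omega_a$, where $h=h_0+\zeta(\zeta-a)k$ and $k\in H^1(\D)^n$.

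As $\mu$ is absolutely continuous, approximation by Poisson means extends (\ref{eq:HB}) to measurable maps $f:\partial\D\to\Omega$ with finitely many values. Set
$$
\sigma(\zeta)=\sup_{z\in\Omega}\Re\left(\bar\zeta h(\zeta)\cdot z\right)\ge0,\ \ \ \zeta\in\partial\D.
$$
Using a dense sequence in $\Omega$ and monotone convergence, we get $\int\sigma\,d\omega_a\le M$. Let $S$ be the Poisson integral of $\sigma$, so that $S(a)\le M$.

For $\psi\in\Hol(\D,\Omega)$ we have $\Po(h\cdot\psi)\le S$. This is clear for the maps $\psi(t\zeta)$ with $t<1$, and it follows in general by letting $t\to1$. By (\ref{eq:Values}),
$$
\Po(h\cdot\varphi)(a)=\Po(h_0\cdot\varphi)(a)=M\ge S(a).
$$
The maximum principle gives $\Po(h\cdot\varphi)=S$, and (\ref{eq:Extremal}) follows.
\end{proof}

\begin{lemma}\label{lm:Pairs}
For $(x,\xi)\in T^*\Omega$, let ${\mathcal E}(x,\xi)$ be the set of extremal pairs with $\varphi(0)=x$ and $h(0)=\xi$. This set is nonempty and convex. If $(\varphi,h)\in{\mathcal E}(x,\xi)$, then
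\begin{enumerate}
\item $h\cdot\varphi'\equiv H(x,\xi)$;
\item $\left(\varphi(\lambda\,\cdot),\bar\lambda h(\lambda\,\cdot)\right)\in{\mathcal E}(x,\bar\lambda\xi)$ whenever $|\lambda|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\varphi$ with $\varphi(0)=x$ and $\Re\xi\cdot\varphi'(0)=H(x,\xi)$. By concavity, there is $\xi_1\in\C^n$ with
$$
H(z,\xi)\le H(x,\xi)-\Re\xi_1\cdot(z-x),\ \ \ z\in\Omega.
$$
Then $\varphi$ maximizes $\Re[\xi\cdot\psi'(0)+\xi_1\cdot\psi(0)]$. Lemma \ref{lm:Duality}, with $a=0$ and $h_0=\xi+\zeta\xi_1$, shows that ${\mathcal E}(x,\xi)$ is nonempty.

Let $(\varphi,h)$ be any element of ${\mathcal E}(x,\xi)$. Evaluating (\ref{eq:Extremal}) at $0$ for maps with $\psi(0)=x$, we get $\Re\xi\cdot\varphi'(0)=H(x,\xi)$. Next take $\psi(\zeta)=\varphi(e^{it}\zeta)$ in (\ref{eq:Extremal}) and differentiate at $t=0$. This gives
$$
0=\Po(i\zeta\,h\cdot\varphi')=-\Im(h\cdot\varphi').
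$$
So $h\cdot\varphi'$ is a real constant, which proves (1). Assertion (2) follows from the identity $\Po(\bar\lambda q(\lambda\,\cdot))(\zeta)=\Po q(\lambda\zeta)$.

Let $(\tilde\varphi,\tilde h)$ be another element of ${\mathcal E}(x,\xi)$. The harmonic function $\Po(h\cdot(\tilde\varphi-\varphi))$ is nonpositive, and it vanishes at $0$ by (1). Hence it vanishes identically, and $(\tilde\varphi,h)$ is an extremal pair. Thus ${\mathcal E}(x,\xi)$ is the product of its two projections. These are convex, because (\ref{eq:Extremal}) is affine in $\varphi$ and in $h$ separately.
\end{proof}

An automorphism $\gamma$ acts on $T^*\Omega$ by $(x,\xi)\mapsto(\gamma x,\xi\circ(d\gamma_x)^{-1})$. This action preserves $H$ and Lebesgue measure. We now construct the map which replaces the geodesic flow.

\begin{proposition}\label{prop:Flow}
Let $0<r<1$. There is a measurable map $T_r$ into $T^*\Omega$, defined on an $\Aut(\Omega)$-invariant subset of full measure in $T^*\Omega$, such that
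\begin{equation}\label{eq:Flow}
T_r(x,\xi)=\left(\varphi(r),\frac{h(r)}{1-r^2}\right)\ \ \ \text{for every }(\varphi,h)\in{\mathcal E}(x,\xi).
\end{equation}
The map $T_r$ commutes with $\Aut(\Omega)$, and it preserves $H$ and Lebesgue measure.
\end{proposition}

\begin{proof}
Let ${\mathcal N}$ be the set of all $(x,\xi;y,\eta)\in T^*\Omega\times T^*\Omega$ such that $(x,y)\in W_r$ and
\begin{equation}\label{eq:Normal}
\Re\left[\eta\cdot(y'-y)-\xi\cdot(x'-x)\right]\le0\ \ \ \text{for all }(x',y')\in W_r.
\end{equation}
In other words, $(-\xi,\eta)$ is an outer conormal of $W_r$ at $(x,y)$, possibly zero. Since $W_r$ is convex, it is equivalent to require only that the left side of (\ref{eq:Normal}) be at most $o(|x'-x|+|y'-y|)$ as $(x',y')\to(x,y)$ in $W_r$. This condition is preserved by diffeomorphisms. Hence ${\mathcal N}$ is invariant under the diagonal action of $\Aut(\Omega)$. It is also invariant under the involution
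\begin{equation}\label{eq:Flip}
(x,\xi;y,\eta)\mapsto(y,-\eta;x,-\xi).
\end{equation}

We claim that
\begin{equation}\label{eq:Description}
{\mathcal N}=\left\{\left(\varphi(0),h(0);\varphi(r),\frac{h(r)}{1-r^2}\right):(\varphi,h)\text{ is an extremal pair}\right\}.
\end{equation}
By (\ref{eq:Values}), the inequality (\ref{eq:Extremal}) at $\zeta=r$ is exactly (\ref{eq:Normal}). This gives one inclusion. Conversely, given a point of ${\mathcal N}$, choose $\varphi\in\Hol(\D,\Omega)$ with $\varphi(0)=x$ and $\varphi(r)=y$, and an affine map $h_0$ with $h_0(0)=\xi$ and $h_0(r)=(1-r^2)\eta$. Then $\varphi$ maximizes $\Po(h_0\cdot\psi)(r)$, and Lemma \ref{lm:Duality} with $a=r$ gives the other inclusion.

Since $(1-r^2)\varphi'(r)\in I_{\varphi(r)}$, Lemma \ref{lm:Pairs} shows that on ${\mathcal N}$,
$$
H(y,\eta)\ge h(r)\cdot\varphi'(r)=H(x,\xi).
$$
By (\ref{eq:Flip}), equality holds. Lemma \ref{lm:Pairs} and (\ref{eq:Description}) also show that every fiber of the first projection ${\mathcal N}\to T^*\Omega$ is nonempty and convex. By (\ref{eq:Flip}), the same is true for the second projection.

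To compare measures we use Minty's parametrization \cite{Minty}. Identify $\C^n$ with $\R^{2n}$, and identify covectors with vectors by the Euclidean inner product. Let $P=(P_1,P_2)$ be the nearest point map of $\R^{2n}\times\R^{2n}$ onto the closed convex set $\overline{W_r}$. On the open set $U=P^{-1}(\Omega\times\Omega)$ define Lipschitz maps into $T^*\Omega$ by
$$
\pi_1(w)=\left(P_1(w),P_1(w)-w_1\right),\ \ \ \pi_2(w)=\left(P_2(w),w_2-P_2(w)\right).
$$
Then $(\pi_1,\pi_2)$ is a homeomorphism of $U$ onto ${\mathcal N}$, with inverse $w=(x-\xi,y+\eta)$.

The map $P$ is Lipschitz, and it is the gradient of $\frac12|w|^2-\frac12{\rm dist}(w,W_r)^2$. So its differential is symmetric a.e. If $\omega=\sum dx_i\wedge d\xi_i$ is the symplectic form in real coordinates, it follows that
$$
\pi_2^*\omega-\pi_1^*\omega=\sum_{i=1}^{4n}dP^i\wedge dw^i=0\ \ \ \text{a.e.},
$$
where $P^i$ and $w^i$ are the real components. Taking top exterior powers, we see that $\pi_1$ and $\pi_2$ have the same Jacobian a.e. Call its modulus $J$.

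The area formula (cf. \cite{EvansGariepy}, \S 3.3) states that for Borel functions $F\ge0$ on $U$,
\begin{equation}\label{eq:Area}
\int_UFJ=\int_{T^*\Omega}\ \sum_{w\in\pi_i^{-1}(z)}F(w)\,dz,\ \ \ i=1,2.
\end{equation}
As $J$ is bounded, almost every fiber of $\pi_i$ is at most countable. But each fiber is homeomorphic to a nonempty convex set. So almost every fiber is a single point.

Define $T_r=\pi_2\circ\pi_1^{-1}$ on the set where the fiber of $\pi_1$ is a single point. It is measurable because $U$ is $\sigma$-compact. The properties of ${\mathcal N}$ show that its domain is invariant, that (\ref{eq:Flow}) holds, and that $T_r$ commutes with $\Aut(\Omega)$ and preserves $H$. Finally, let $f\ge0$ be a Borel function on $T^*\Omega$. Applying (\ref{eq:Area}) to $F=f\circ\pi_2$, for $i=1$ and for $i=2$, we get
$$
\int_{T^*\Omega}f\circ T_r=\int_U(f\circ\pi_2)\,J=\int_{T^*\Omega}f. \qedhere
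$$
\end{proof}

\section{Proofs of Theorem \ref{th:Convex} and Theorem \ref{th:Local}}

\begin{proposition}\label{prop:Nondiscrete}
Let $\Omega\subset\C^n$, $n\ge1$, be a convex domain containing no complex affine line. If $\Omega/\Gamma$ has finite Carath\'eodory volume for some discrete subgroup $\Gamma\subset\Aut(\Omega)$, then $\Aut(\Omega)$ is not discrete.
\end{proposition}

\begin{proof}
By Lempert's theorem \cite{Lempert82}, $I_x$ is the closed unit ball of $C_\Omega(x,\cdot)$. By (\ref{eq:John}), the volume of $\{\xi:H(x,\xi)\le1\}$ is at most $C_n/|I_x|$. With $\beta$ as in Section 2, the measure $\beta(x)\,dx\,d\xi$ on $\{0<H\le1\}$ is therefore finite. Let $m$ be its normalization to a probability measure. It is invariant under the rotations $\xi\mapsto\lambda\xi$, $|\lambda|=1$.

Fix $0<r<1$. Write $T_r(x,\xi)=(y,\eta)$ and set
$$
L(x,\xi)=\log\frac{H(x,\eta)}{H(y,\eta)}.
$$
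Since $(x,y)\in W_r$, Lemma \ref{lm:Harnack} gives $|L|\le\log Q_r$. We estimate the mean of $L$ from both sides.

For almost every $(x,\xi)$, the map $T_r$ is defined at $(x,\bar\lambda\xi)$ for almost every $\lambda\in\partial\D$. Choose $(\varphi,h)\in{\mathcal E}(x,\xi)$. By Lemma \ref{lm:Pairs} and Proposition \ref{prop:Flow},
$$
L(x,\bar\lambda\xi)=\log\frac{H(x,h(r\lambda))}{(1-r^2)\,H(x,\xi)}.
$$
The function $\log H(x,h(\cdot))$ is subharmonic, since $H(x,\cdot)$ is a complex norm. Its value at $0$ is $\log H(x,\xi)$. Averaging over $\lambda$ and then integrating, we obtain
\begin{equation}\label{eq:Lower}
\int L\,dm\ge\log\frac1{1-r^2}\ge\log Q_r-\log4.
\end{equation}

Next fix a closed ball $E\subset\Omega$. Let $f$ be the characteristic function of the $\Gamma$-invariant set $\{(x,\xi):x\in\Gamma E,\ 0<H(x,\xi)\le1\}$, and put $\kappa=\int f\,dm>0$. The function $f\circ T_r$ is $\Gamma$-invariant. Regard $\beta$ as a function on $T^*\Omega$. Then $\beta'=\beta\circ T_r$ satisfies $\sum_\gamma\beta'\circ\gamma=1$ a.e. By (\ref{eq:Cutoff}) and Proposition \ref{prop:Flow},
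$$
\int_{T^*\Omega}\beta\,(f\circ T_r)=\int_{T^*\Omega}(\beta f)\circ T_r=\int_{T^*\Omega}\beta f.
$$
Thus the set of $(x,\xi)$ with $y\in\Gamma E$ has $m$-measure $\kappa$, for every $r$.

Suppose that $\Aut(\Omega)$ is discrete. By Proposition \ref{prop:Gap}, $L\le\alpha\log Q_r+\log C$ on this set, where $\alpha<1$ and $C$ do not depend on $r$. Hence
\begin{equation}\label{eq:Upper}
\int L\,dm\le\left(1-\kappa(1-\alpha)\right)\log Q_r+\log C.
\end{equation}
As $r\to1$, (\ref{eq:Lower}) and (\ref{eq:Upper}) contradict each other.
\end{proof}

We also need to know that a factor of a convex domain is convex. For the polydisc this goes back to Suffridge \cite{Suffridge}.

\begin{lemma}\label{lm:Factor}
Let $\Sigma$ be a bounded domain, $Y$ a connected complex manifold, and $f:\Sigma\times Y\to\Omega$ a biholomorphism onto a convex domain. Then each $f(\{z\}\times Y)$ is a convex domain in a complex affine subspace.
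\end{lemma}

\begin{proof}
Let $\pi:\Omega\to\Sigma$ be the first component of $f^{-1}$. Fix $y_0\in Y$ and $0\le t\le1$. The maps
$$
\Psi_y(z)=\pi\left((1-t)f(z,y_0)+tf(z,y)\right)
$$
send $\Sigma$ to itself and depend holomorphically on $(z,y)$. Also $\Psi_{y_0}={\rm id}$. Take local coordinates $y$ centered at $y_0$, and suppose that
$$
\Psi_y(z)=z+R_k(z,y)+O(|y|^{k+1}),
$$
where $R_k$ is homogeneous of degree $k\ge1$ in $y$. As in Cartan's uniqueness theorem, the $j$-th iterate of $\Psi_y$ is $z+jR_k(z,y)+O(|y|^{k+1})$. The iterates are uniformly bounded, so Cauchy's estimates give $R_k=0$. By induction on $k$, $\Psi_y={\rm id}$ for $y$ near $y_0$, hence for all $y\in Y$.

This says that the fibers of $\pi$ are convex. A convex complex submanifold is open in its affine hull, and that hull is a complex affine subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Convex}]
By Theorem \ref{th:Splitting}, $\Omega\cong\Sigma\times Y$. Here $\Sigma$ is a bounded symmetric domain or a point, $\Aut(Y)$ is discrete, and $Y/\Gamma_Y$ has finite Carath\'eodory volume. By Lemma \ref{lm:Factor}, $Y$ is biholomorphic to a convex domain in a complex affine subspace. This domain is contained in $\Omega$, so it contains no complex line. Proposition \ref{prop:Nondiscrete} now forces $\dim Y=0$.
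\end{proof}

Corollary \ref{cor:Zariski} follows, since a convex domain is simply connected and the covering is therefore Galois.

\begin{proof}[Proof of Theorem \ref{th:Local}]
Let $U'\subset\subset U$ be a coordinate ball centered at $p$. In the given coordinates, $\Omega'=\Omega\cap U'$ is a bounded convex domain and $p$ is an extreme point of $\overline{\Omega'}$. By Straszewicz's theorem (cf. \cite{Schneider}, \S 1.4), extreme points are limits of exposed points. So there are a point $q\in U'\cap\overline{\Omega'}$ and a real affine function $a$ of the coordinates with $a(q)=0$ and $a<0$ on $\overline{\Omega'}\setminus\{q\}$.

Choose $c>0$ with $a<-2c$ on $\overline{\Omega'}\cap\partial U'$. Put $\psi=\max\{a,-c\}$ on $\Omega'$ and $\psi=-c$ on $\Omega\setminus\Omega'$. Then $\psi$ is a negative psh function on $\Omega$ with bounded Euclidean gradient. Moreover, $\psi(z_j)\to0$ if and only if $z_j\to q$.

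By Cauchy's estimates, the function
$$
u=\sup_{\gamma\in\Gamma}\psi\circ\gamma
$$
is locally Lipschitz. It is also bounded, psh and $\Gamma$-invariant. By Proposition \ref{prop:Liouville}, both $u$ and $e^u$ are harmonic, so $u$ is constant. Since $\sup u=0$, we have $u\equiv0$. Fix $x_0\in\Omega$. Then there are $\gamma_j\in\Gamma$ with $\gamma_jx_0\to q$.

By Montel's theorem, we may assume that $\gamma_j$ converges locally uniformly to a holomorphic map $\gamma_\infty:\Omega\to\overline\Omega$. Near $x_0$, the pluriharmonic function $a\circ\gamma_\infty$ is nonpositive, and it vanishes at $x_0$. Hence $\gamma_\infty\equiv q$ near $x_0$, and so on all of $\Omega$. It follows that each compact subset of $\Omega$ lies in $\gamma_j^{-1}(\Omega')$ for large $j$.

Apply Lemma \ref{lm:Rescaling} to the convex domain $\Omega'$, the maps $\gamma_j^{-1}:\Omega'\to\Omega$ and the points $y_j=\gamma_jx_0$. It shows that $\Omega$ is biholomorphic to a convex domain. That domain contains no complex line, because $\Omega$ is bounded. Theorem \ref{th:Convex} completes the proof.
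\end{proof}

Real convexity is used above to pass from a real line in a rescaled limit to a group of translations. Our argument therefore leaves the following question open.

\begin{problem}
Does Theorem \ref{th:Convex} hold for bounded $\C$-convex domains?
\end{problem}

\end{document}
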